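\documentclass{article}
\usepackage{amsmath, amsfonts, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\MA}{\mathrm{MA}_{K_0}}
\newcommand{\CC}{\mathcal C}
\newcommand{\WW}{\mathcal W}

\title{A J\"orgens--Calabi--Pogorelov theorem for nonlocal Monge--Amp\`ere equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the conjecture of Caffarelli and Silvestre that a convex function whose nonlocal Monge--Amp\`ere operator equals one in the full space is a quadratic polynomial. The result holds in every dimension and for every kernel, with no growth or regularity assumption. It follows from a Liouville theorem for a class of affine invariant nonlocal equations which need not be concave.
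\end{abstract}

\section{Introduction}

The only convex solutions of the Monge--Amp\`ere equation
\[ \det D^2 u = 1 \qquad \text{in } \R^d \]
are quadratic polynomials. This is the theorem of J\"orgens \cite{J}, Calabi \cite{Ca} and Pogorelov \cite{P}. It differs from most Liouville theorems in that nothing is assumed about $u$ at infinity.

Caffarelli and Silvestre \cite{CS} introduced a nonlocal version of the operator $(\det D^2u)^{1/d}$. Given a kernel $K_0\ge0$, it is
\[ \MA u(x) = \inf_K \int_{\R^d} \big(u(x+y)-u(x)-y\cdot\nabla u(x)\big) K(y) \dd y, \]
where $K$ runs over all kernels with the same distribution function as $K_0$. In \cite[Section 6.4]{CS} they conjectured that, for $K_0(y)=|y|^{-d-s}\chi_{B_1}(y)$ with $s\in(1,2)$, every convex solution of
\begin{equation} \label{e:main}
\MA u = 1 \qquad \text{in } \R^d
\end{equation}
is a quadratic polynomial.

In this article we prove the conjecture. In fact, we find all the solutions of \eqref{e:main} for every kernel. There is no loss in taking $K_0$ radial and nonincreasing, and the answer depends only on the second moment
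\[ \sigma = \int_{\R^d} |y|^2 K_0(y) \dd y. \]
\emph{If $\sigma<\infty$, the convex solutions of \eqref{e:main} are exactly the convex quadratic polynomials with $\det D^2u=(2/\sigma)^d$. If $\sigma=\infty$, there are none.} This is Theorem \ref{t:main}. The second case includes the kernel of the fractional Laplacian.

The proof does not use the concavity of $\MA$. It applies to any affine invariant equation which has a strong comparison principle, is stable under limits, and agrees with the classical equation at large scales (Theorem \ref{t:general}). In this way we also obtain the Liouville theorem for the operator of Caffarelli and Charro \cite{CC} with a truncated kernel.

Another consequence is geometric. Archimedes showed that the tangent planes of a paraboloid, raised by a fixed height $h$, cut off caps of equal volume. We prove that this property, for a \emph{single} value of $h$, characterizes paraboloids among entire convex graphs (Corollary \ref{c:arch}). The converses we know of assume it for all small $h$ \cite{KK}, or assume that the outer surface is already a paraboloid \cite{CFR}. The statement is the counterpart for graphs of the homothety problem for floating bodies \cite{SW}.

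Earlier work on global solutions of nonlocal Monge--Amp\`ere equations \cite{CC,CS,CSC,JS} deals with existence and regularity when the behavior at infinity is prescribed. As far as we know, the conjecture was open even for smooth solutions with quadratic growth. The main difficulty is that the optimal kernels follow the sections of $u$, whose eccentricity is not controlled a priori. The equation is therefore not uniformly elliptic, and no analog of Pogorelov's estimate is at hand.

We avoid this by making no estimate at small scales. We first show that the large sections of $u$ are almost ellipsoids, uniformly in the base point. This uses the classical theorem, in the spirit of the work of Caffarelli and Li \cite{CL1,CL2}. Next we linearize around paraboloids, as in Savin's theory of small perturbations \cite{Sav}, with a choice of scales borrowed from the blow-up arguments of Simon \cite{Sim} and Serra \cite{Ser}. The uniformity in the base point takes the place of a Harnack inequality. The outcome is that $u$ differs from a quadratic polynomial by a function whose increments grow like a square root. We remove this remainder by comparing $u$ with its own translates, following an idea that goes back to Choquet and Deny \cite{CD}.

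Section \ref{s:def} contains the definitions. In section \ref{s:sections} we estimate the volume and the shape of large sections. In section \ref{s:infinity} we determine the behavior of solutions at infinity, and in section \ref{s:liouville} we prove the general Liouville theorem. Section \ref{s:concrete} applies it to \eqref{e:main} and to the other equations above. Section \ref{s:remarks} collects a few remarks and questions.

\section{Definitions}
\label{s:def}

\subsection{The operator with a general kernel}

Throughout, $d\ge1$ and $u:\R^d\to\R$ is convex. For $x\in\R^d$ and $b$ in the subdifferential $\partial u(x)$, we write
\[ u_{x,b}(y) = u(x+y)-u(x)-b\cdot y. \]
These functions belong to the class $\CC$ of convex functions $v:\R^d\to[0,\infty)$ with $v(0)=0$. The \emph{sections} of $v\in\CC$ are the sets $\{v<t\}$ with $t>0$. Either they are all bounded, and we call $v$ \emph{coercive}, or they all have infinite measure. The radial rearrangement of $v$ is
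\[ v^\sharp(r) = \inf\big\{t>0 : |\{v<t\}|\ge|B_r|\big\}. \]
It vanishes identically if $v$ is not coercive. If $v$ is coercive, then $|\{v<t\}|$ is continuous and strictly increasing in $t>0$, so $|\{v<v^\sharp(r)\}|=|B_r|$ whenever $v^\sharp(r)>0$.

The rearrangement is monotone in $v$ and invariant under linear maps of determinant one. If $v\le a|y|^2$ in $B_R$, then $v^\sharp(r)\le ar^2$ for $r\le R$. By convexity, the same is true with both inequalities reversed. Finally, if $v_k\to v$ locally uniformly in $\CC$ and $v$ is coercive, then $v_k^\sharp\to v^\sharp$ pointwise. Indeed, for $0<t'<t<t''$ and $k$ large, $\{v<t'\}\subset\{v_k<t\}\subset\{v<t''\}$.

By a \emph{kernel} $K_0$ we mean a radial nonincreasing function from $\R^d\setminus\{0\}$ to $[0,\infty)$ which tends to zero at infinity and is not identically zero. We write $K\sim K_0$ if $K\geq0$ and $|\{K>t\}|=|\{K_0>t\}|$ for all $t>0$. As in \cite{CS}, the operator is defined at every point by
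\[ \MA u(x) = \sup_{b\in\partial u(x)}\ \inf_{K\sim K_0}\int_{\R^d} u_{x,b}(y)K(y)\dd y. \]
The following formula appears in \cite[Section 3]{CS} for the fractional kernel.

\begin{lemma} \label{l:formula}
For every $v\in\CC$,
\[ \inf_{K\sim K_0}\int vK\dd y = \int v^\sharp(|y|)K_0(y)\dd y. \]
If $v$ is coercive, the infimum is attained. If moreover it is positive, the optimal $K$ can be taken positive near the origin.
\end{lemma}

\begin{proof}
If $|E|=|B_r|$, then
\[ \int_E v\dd y\ge\int_0^\infty\big(|B_r|-|\{v<t\}|\big)^+\dd t=\int_{B_r}v^\sharp(|y|)\dd y. \]
Applying this to the level sets of $K$ gives the inequality $\ge$.

Let $v$ be coercive. Define $\rho(y)$ by $|B_{\rho(y)}|=|\{v<v(y)\}|$ if $v(y)>0$, and by $|B_{\rho(y)}|=|\{v=0\}\cap B_{|y|}|$ if $v(y)=0$. Then $|\{\rho<r\}|=|B_r|$ and $v=v^\sharp(\rho)$ almost everywhere. Thus $K=K_0(\rho)$ gives equality. If $\int vK>0$, then $K(y_0)>0$ at some point with $v(y_0)>0$, and then $K>0$ in $\{v<v(y_0)\}$.

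If $v$ is not coercive, we move the shells $\{2^j<K_0\le2^{j+1}\}$, one at a time, to disjoint subsets of sections of $v$ of very small height. This is possible because the shells have finite measure and the sections do not. The resulting integral is as small as we like.
\end{proof}

\subsection{A class of affine invariant equations}

We consider equations of the form $F(u_{x,b})=0$. They are normalized so that the model solution is $|x|^2$.

\begin{defn} \label{d:admissible}
A map $F:\CC\to[-\infty,+\infty]$ is \emph{admissible} if it has the following properties.
\begin{itemize}
\item[(A)] \emph{Affine invariance.} $F(v\circ A)=F(v)$ for every matrix $A$ with $\det A=1$.
\item[(B)] \emph{Strong comparison.} If $v_1\le v_2$ are coercive and $F(v_2)\le0\le F(v_1)$, then $v_1=v_2$ in a neighborhood of the origin.
\item[(C)] \emph{Stability.} If $v_k\to v$ locally uniformly and all these functions are coercive, then $F(v)\le\liminf F(v_k)$. If in addition $v_k\le C|y|^2$ in $\R^d$ for some fixed $C$, then $F(v)=\lim F(v_k)$.
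\item[(D)] \emph{Consistency at large scales.} For every $N>0$ there is $R_N$ such that, whenever $R\ge R_N$ and $R^{-2}\le\eps\le1$:
\begin{itemize}
\item[(D$+$)] if $v\ge(1+\eps)|y|^2$ in $B_R$ and $v^\sharp(r)\ge(1-N\eps)r^2$ for all $r\ge R$, then $F(v)>0$;
\item[(D$-$)] if $v\le(1-\eps)|y|^2$ in $B_R$ and $v^\sharp(r)\le(1+N\eps)r^2$ for all $r\ge R$, then $F(v)<0$.
\end{itemize}
\end{itemize}
\end{defn}

Condition (D) says that the tails cannot compensate for an error of one sign in a large ball.

\begin{defn} \label{d:solution}
A convex function $u:\R^d\to\R$ is a \emph{solution} for $F$ if
\begin{itemize}
\item[(i)] $F(u_{x,b})\le0$ for every $x\in\R^d$ and $b\in\partial u(x)$;
\item[(ii)] $F(u_{x,b})\ge0$ whenever $u_{x,b}(y)\le C|y|^2$ for some $C$ and all small $y$.
\end{itemize}
\end{defn}

In case (ii) we have $\partial u(x)=\{b\}$. Hence, by Lemma \ref{l:formula}, a pointwise solution of \eqref{e:main} is a solution for $F(v)=\int v^\sharp K_0-1$. The set of solutions is invariant under translations and under the addition of affine functions. By (A), it is also invariant under linear maps of determinant one.

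The letter $Q$ always denotes a \emph{unimodular form}, that is, $Q(y)=|A^{-1}y|^2$ with $\det A=1$. The ellipsoid
\[ E_Q(z,\rho)=\{y:Q(y-z)\le\rho^2\} \]
has measure $|B_\rho|$. By (A), condition (D) holds with $Q$ and $E_Q(0,R)$ in place of $|y|^2$ and $B_R$. John's lemma says that every bounded open convex set $S$ with $|S|=|B_r|$ satisfies
\begin{equation} \label{e:john}
E_Q(z,\rho)\subset\overline S\subset E_Q(z,d\rho)\qquad\text{for some } Q,\ z \text{ and } \rho\in[r/d,r].
\end{equation}

We will often touch $v=u_{x,b}$ with a polynomial $P=aQ+\text{affine}$, where $a>0$. Suppose that $v-P$ has a local minimum or a local maximum at $y_0$. In both cases convexity gives $b'=b+\nabla P(y_0)\in\partial u(x+y_0)$, and $v'=u_{x+y_0,b'}$ satisfies
\begin{equation} \label{e:touch}
v'(y)-aQ(y)=(v-P)(y_0+y)-(v-P)(y_0).
\end{equation}
In the case of a maximum, condition (ii) applies to $v'$.

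\section{Some properties of large sections}
\label{s:sections}

The first lemma holds for any convex function.

\begin{lemma}[Sliding paraboloids] \label{l:slide}
Let $v=u_{x,b}$, $t>0$ and $S=\{v<t\}$.
\begin{itemize}
\item[a)] If $S\subset E_Q(z,\rho)$, then some $v'=u_{x',b'}$ satisfies $v'\ge\frac t{2\rho^2}Q$ in $E_Q(0,\rho)$.
\item[b)] If $E_Q(z,\rho)\subset\overline S$, then there is $y_0\in E_Q(z,\rho/2)$ such that $v'=u_{x+y_0,b'}$, with $b'=b+\frac{4t}{\rho^2}\nabla Q(y_0-z)$, satisfies $v'\le\frac{4t}{\rho^2}Q$ in $E_Q(0,\rho/2)$.
\end{itemize}
\end{lemma}

\begin{proof}
For a), let $a=t/(2\rho^2)$ and $P(y)=aQ(y-z)$. The function $v-P$ is nonpositive at the origin and at least $t/2$ on $\partial S$. So its minimum over $\overline S$ is attained at some $y_0\in S$. By \eqref{e:touch}, $v'\ge aQ$ in $S-y_0$ and $v'\ge t/2$ on the boundary of this set. By convexity, $v'\ge t/2$ outside it too. Since $aQ\le t/2$ in $E_Q(0,\rho)$, the claim follows.

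For b), let $P(y)=4t\rho^{-2}Q(y-z)$, and let $y_0$ maximize $v-P$ over $E_Q(z,\rho)$. The maximum is at least $v(z)\ge0$, so $P(y_0)\le t$. This means that $y_0\in E_Q(z,\rho/2)$, and we conclude with \eqref{e:touch}.
\end{proof}

From here to the end of section \ref{s:liouville}, $F$ is admissible and $u$ is a solution. No constant depends on the base point $(x,b)$.

\begin{lemma}[Volume of the sections] \label{l:volume}
There is $r_0$ such that every $v=u_{x,b}$ satisfies
\[ \frac{r^2}{8d^2}\le v^\sharp(r)\le4d^2r^2\qquad\text{for } r\ge r_0. \]
In particular $v$ is coercive, and there is $t_0$ such that $ct^{d/2}\le|\{v<t\}|\le Ct^{d/2}$ for $t\ge t_0$.
\end{lemma}

\begin{proof}
Suppose that $t=v^\sharp(r)>4d^2r^2$. The section $\{v<t\}$ has measure $|B_r|$, so it lies in some $E_Q(z,dr)$. Lemma \ref{l:slide} a) gives $v'=u_{x',b'}$ with $v'\ge2Q$ in $E_Q(0,dr)$. We apply (D$+$) with $\eps=N=1$, for which the condition on the tail is empty. If $r$ is large we get $F(v')>0$, contrary to (i). This proves the upper bound for all $(x,b)$.

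Now suppose that $v^\sharp(r)<t:=r^2/(8d^2)$. Then $\{v<t\}$ contains a bounded open convex set of measure $|B_r|$, so its closure contains some $E_Q(z,r/d)$. Lemma \ref{l:slide} b) gives $v'\le Q/2$ in $E_Q(0,r/(2d))$. By the upper bound for $(v')^\sharp$, we can apply (D$-$) with $\eps=1/2$ and $N=8d^2$ if $r$ is large. We get $F(v')<0$, contrary to (ii).
\end{proof}

The volume bounds prevent the base point from lying near the boundary of a large section. This is a version of a well known property of Monge--Amp\`ere measures \cite{C91}, and it gives compactness.

\begin{lemma}[Compactness of the rescalings] \label{l:compact}
Let $v_k=u_{x_k,b_k}$ and $r_k\to\infty$. There are matrices $A_k$ with $\det A_k=1$ such that a subsequence of
\[ V_k(y)=r_k^{-2}v_k(r_kA_ky) \]
converges locally uniformly in $\R^d$.
\end{lemma}

\begin{proof}
Fix $v=u_{x,b}$ and a unit vector $\xi$. Let $S_t=\{v<t\}$ and $h_t(\xi)=\sup_{y\in S_t}\xi\cdot y$. We claim that, for some $c_0>0$ and all $t\ge2t_0$,
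\begin{equation} \label{e:balance}
\eta:=h_{2t}(\xi)-h_t(\xi)\ge c_0W,\qquad\text{where } W=h_{2t}(\xi)+h_{2t}(-\xi).
\end{equation}
Note that $\eta>0$. Take $y_1\in\overline{S_t}$ with $\xi\cdot y_1=h_t(\xi)$, and set
\[ g(y)=v(y)-\frac t{2\eta}\,\xi\cdot(y-y_1),\qquad T=\{g<3t/2\}. \]
We have $g(y_1)\le t$, and $g\ge3t/2$ on $\partial S_{2t}$. Hence $T\subset S_{2t}$, and $g$ has a global minimum which is at most $t$. So $T$ contains a translate of a section of height $t/2$ of some $u_{x',b'}$. By Lemma \ref{l:volume}, $|T|\ge c|S_{2t}|$.

On the other hand, since $v\ge0$, the set $T$ lies in the slab $-3\eta\le\xi\cdot(y-y_1)\le\eta$. The convex set $S_{2t}$ has width $W$ in the direction $\xi$. Comparing it with a double cone, we see that each of its slices orthogonal to $\xi$ has $(d-1)$-dimensional measure at most $d|S_{2t}|/W$. Therefore $|T|\le4d\eta|S_{2t}|/W$, and \eqref{e:balance} follows.

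By John's lemma and Lemma \ref{l:volume}, we can choose $A_k$ so that $\{V_k<1\}$ contains a ball of a fixed radius $c_1$. All its widths are then at least $2c_1$. By \eqref{e:balance}, $h_{2t}\ge c_0W$, so $\{V_k\le1\}\supset B_{2c_0c_1}$ for $k$ large. Also by \eqref{e:balance}, $h_{2t}\ge(1+c_0)h_t$, and so
\[ \{V_k\le2^j\}\supset(1+c_0)^jB_{2c_0c_1}\qquad\text{for all } j\ge0. \]
The nonnegative convex functions $V_k$ are thus locally uniformly bounded, and a subsequence converges.
\end{proof}

\section{The behavior at infinity}
\label{s:infinity}

We measure the distance to paraboloids in an affine invariant way. For $v\in\CC$ and $R>0$, let $\delta(v,R)$ be the infimum of the numbers $\delta$ for which there exist $Q$ and $z$ with
\begin{equation} \label{e:flat}
|v(y)-Q(y-z)|\le\delta R^2\qquad\text{in } E_Q(z,R).
\end{equation}
If \eqref{e:flat} holds with $\delta<1/2$, then $v(z)$ is smaller than all the values of $v$ on the boundary of the ellipsoid. By convexity,
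\begin{equation} \label{e:outside}
v\ge(1-\delta)R^2\qquad\text{outside } E_Q(z,R).
\end{equation}
In particular the origin belongs to the ellipsoid, and
\begin{equation} \label{e:flatcons}
Q(z)\le\delta R^2,\qquad|v^\sharp(R)-R^2|\le\delta R^2.
\end{equation}
The quantity we study is the nonincreasing function
\[ \omega(R)=\sup\big\{\delta(u_{x,b},r): x\in\R^d,\ b\in\partial u(x),\ r\ge R\big\}. \]

We will use the following rescaled form of \eqref{e:touch}. Let $V(y)=r^{-2}u_{x,b}(z+rAy)$ with $\det A=1$, and let $P=aQ+\text{affine}$ with $a>0$. If the minimum of $V-P$ over $E_Q(y_0,\theta)$ is attained at $y_0$, then some $v'=u_{x',b'}$ satisfies
\begin{equation} \label{e:back}
v'\ge aQ'\quad\text{in } E_{Q'}(0,\theta r),\qquad\text{where } Q'=Q\circ A^{-1}.
\end{equation}
For a maximum, the inequality is reversed.

The next lemma is the only place where we need the classical theorem. We use it in the form due to Caffarelli: \emph{a convex viscosity solution of $\det D^2V=c>0$ in $\R^d$ is a quadratic polynomial}. See \cite[Theorem 1.1]{CL1}; the case $d=1$ is trivial.

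\begin{lemma}[Large sections are almost ellipsoids] \label{l:blowdown}
$\omega(R)\to0$ as $R\to\infty$.
\end{lemma}

\begin{proof}
Let $v_k=u_{x_k,b_k}$ and $r_k\to\infty$. It is enough to prove that $\delta(v_k,r_k)\to0$ along a subsequence. Let $V_k\to V$ be as in Lemma \ref{l:compact}. We claim that $\det D^2V=2^d$ in the viscosity sense.

If $V$ is not a supersolution, there is $P=aQ+\text{affine}$ with $a>1$ such that $V-P$ has a strict local minimum at some $y_0$. Then, for a fixed $\theta>0$ and $k$ large, there are points $y_k\to y_0$ such that $y_k$ minimizes $V_k-P$ over $E_Q(y_k,\theta)$. So \eqref{e:back} holds with $r=r_k$. Condition (D$+$), with $\eps=\min(a-1,1)$ and $N=1/\eps$, contradicts (i) for large $k$.

If $V$ is not a subsolution, we find in the same way a strict local maximum with $0<a<1$. By Lemma \ref{l:volume}, we can apply (D$-$) with $\eps=1-a$ and $N=4d^2/\eps$. This contradicts (ii).

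Thus $V$ is a quadratic polynomial. Since $V\ge0=V(0)$, it is a unimodular form. The uniform convergence of $V_k$ in $\{V\le1\}$ gives $\delta(v_k,r_k)\to0$.
\end{proof}

The following lemma is the main step. Since $\omega$ is a supremum over all base points, it controls the solution near every point at smaller scales, which gives compactness. Through \eqref{e:flatcons}, it also controls the tails. The tails are measured only by volumes, so it does not matter whether the ellipsoids drift from one scale to the next.

\begin{lemma}[Rate of convergence] \label{l:rate}
There are $C$ and $R_0$ such that $\omega(R)\le CR^{-3/2}$ for $R\ge R_0$.
\end{lemma}

\begin{proof}
Fix $R_0$ with $\omega(R_0)<1/2$, and assume that $R^{3/2}\omega(R)$ is unbounded in $[R_0,\infty)$. Then there are radii $R_k\to\infty$ such that, with $\omega_k=\omega(R_k)$,
\[ R_k^{3/2}\omega_k\to\infty,\qquad R^{3/2}\omega(R)\le2R_k^{3/2}\omega_k\quad\text{for } R_0\le R\le R_k. \]
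By Lemma \ref{l:blowdown}, $\omega_k\to0$. Choose $v_k=u_{x_k,b_k}$ and $r_k\ge R_k$ with
\begin{equation} \label{e:bad}
\delta(v_k,r_k)\ge\omega_k/2.
\end{equation}
We have $r_k^2\omega_k\to\infty$. Moreover, for each fixed $\theta\in(0,1)$ and $k$ large,
\begin{equation} \label{e:small}
\omega(\theta r_k)\le\omega(\theta R_k)\le2\theta^{-3/2}\omega_k.
\end{equation}

Let $\Lambda\ge8$ be a constant, to be chosen depending only on $d$. Since $\delta(v_k,\Lambda r_k)\le\omega_k$, there are points $z_k$ and matrices $A_k$ of determinant one such that
\[ V_k(y):=r_k^{-2}v_k(z_k+r_kA_ky)=|y|^2+\omega_kw_k(y),\qquad|w_k|\le2\Lambda^2\ \text{ in } B_\Lambda. \]

\medskip\noindent\emph{Step 1. The functions $w_k$ are equicontinuous in $B_{\Lambda/2}$.}
Fix $y_0\in B_{\Lambda/2}$ and $\theta\in(0,1)$. Take $p_k\in\partial V_k(y_0)$ and let
\[ V_k'(y)=V_k(y_0+y)-V_k(y_0)-p_k\cdot y. \]
The convex functions $V_k$ converge to $|y|^2$ uniformly in $B_\Lambda$. Hence $p_k\to2y_0$, and $V_k'\to|y|^2$ uniformly in $B_1$. Each $V_k'$ has the form $r_k^{-2}u_{x,b}(r_kA_ky)$. So, by \eqref{e:small}, there are $Q_k$ and $\zeta_k$ with
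\[ |V_k'(y)-Q_k(y-\zeta_k)|\le3\theta^{1/2}\omega_k\qquad\text{in } E_{Q_k}(\zeta_k,\theta). \]
By \eqref{e:outside}, $V_k'\ge\theta^2-o(1)$ outside this ellipsoid, while $V_k'\le\theta^2/4+o(1)$ in $B_{\theta/2}$. Therefore the ellipsoid contains $B_{\theta/2}$ for large $k$.

It follows that in $B_{\theta/2}(y_0)$ the function $w_k$ is within $3\theta^{1/2}$ of a polynomial of degree at most two. This polynomial is bounded by $2\Lambda^2+3$ in that ball, so its gradient is bounded there by $C\Lambda^2/\theta$. For large $k$ we obtain
\[ |w_k(y)-w_k(y_0)|\le6\theta^{1/2}+C\Lambda^2\theta^{-1}|y-y_0|\qquad\text{in } B_{\theta/2}(y_0). \]
Since $\theta$ is arbitrary and each $w_k$ is continuous, the sequence is equicontinuous at $y_0$. Along a subsequence, $w_k\to w$ locally uniformly in $B_{\Lambda/2}$.

\medskip\noindent\emph{Step 2. The limit $w$ is harmonic.}
We check this in the viscosity sense. Suppose that $\varphi$ is a quadratic polynomial with $\Delta\varphi>0$, and that $w-\varphi$ has a strict local minimum at $y_0$. Write
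\[ P_k:=|y|^2+\omega_k\varphi=a_kQ_k+\text{affine}. \]
Then $Q_k\to|y|^2$ and
\begin{equation} \label{e:ak}
a_k=\det\big(I+\tfrac12\omega_kD^2\varphi\big)^{1/d}=1+\frac{\Delta\varphi}{2d}\,\omega_k+O(\omega_k^2).
\end{equation}
Thus $\eps_k:=a_k-1$ satisfies $c\,\omega_k\le\eps_k\le1$, for some $c>0$ and all large $k$.

We have $V_k-P_k=\omega_k(w_k-\varphi)$. So there are a fixed $\theta\in(0,1)$ and points $y_k\to y_0$ such that $y_k$ minimizes $V_k-P_k$ over $E_{Q_k}(y_k,\theta)$. By \eqref{e:back}, some $v'=u_{x',b'}$ satisfies
\[ v'\ge(1+\eps_k)Q'\qquad\text{in } E_{Q'}(0,\theta r_k). \]
By \eqref{e:flatcons} and \eqref{e:small}, its tail satisfies
\[ |(v')^\sharp(r)-r^2|\le N\eps_kr^2\quad\text{for } r\ge\theta r_k,\qquad\text{where } N=2\theta^{-3/2}/c. \]
The number $N$ does not depend on $k$. For large $k$ we have $\theta r_k\ge R_N$, and also $\eps_k\ge(\theta r_k)^{-2}$ because $r_k^2\omega_k\to\infty$. Then (D$+$) gives $F(v')>0$, contrary to (i).

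A strict local maximum with $\Delta\varphi<0$ is excluded in the same way, using $\eps_k=1-a_k$, (D$-$) and (ii).

\medskip\noindent\emph{Step 3. Conclusion.}
Let $\pi$ be the second order Taylor polynomial of $w$ at the origin. Since $w$ is harmonic and $|w|\le2\Lambda^2$ in $B_{\Lambda/2}$, we have $|w-\pi|\le C_d/\Lambda$ in $B_2$. Completing the square,
\[ |y|^2+\omega_k\pi(y)=a_kQ_k(y-\zeta_k)+c_k, \]
where $Q_k\to|y|^2$ and $\zeta_k\to0$. Since $\Delta\pi=0$, the expansion \eqref{e:ak} gives $a_k=1+O(\omega_k^2)$. Therefore
\[ |V_k(y)-Q_k(y-\zeta_k)-c_k|\le e_k:=\big(C_d/\Lambda+o(1)\big)\omega_k\qquad\text{in } B_2. \]
From $V_k(\zeta_k)\ge0$ we get $c_k\ge-e_k$. By \eqref{e:flatcons}, $V_k$ vanishes at a point of $B_2$, and so $c_k\le e_k$. Since $E_{Q_k}(\zeta_k,1)\subset B_2$ for large $k$, we conclude that $\delta(v_k,r_k)\le2e_k$. This contradicts \eqref{e:bad} if $\Lambda>4C_d$.
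\end{proof}

The rate is summable over dyadic scales, so the approximating paraboloids converge.

\begin{lemma}[The asymptotic paraboloid] \label{l:asymptotic}
There are a unimodular form $Q$, an affine function $\ell$ and a constant $C$ such that $w=u-Q-\ell$ satisfies
\[ |w(x+y)-w(x)|\le C(1+Q(y))^{1/4}\qquad\text{for all } x,y\in\R^d. \]
\end{lemma}

\begin{proof}
Fix $v=u_{x,b}$. Let $\rho_j=2^j\rho_0$, with $\rho_0$ large and independent of $(x,b)$. By Lemma \ref{l:rate}, there are paraboloids $P_j(y)=Q_j(y-z_j)$ such that
\[ |v-P_j|\le\delta_j\rho_j^2\quad\text{in } E_j:=E_{Q_j}(z_j,\rho_j),\qquad\delta_j=C\rho_j^{-3/2}\le1/100. \]
By \eqref{e:outside}, $E_j\subset E_{j+1}$. Hence $|P_{j+1}-P_j|\le3\delta_j\rho_j^2$ in $E_j$. Taking second differences at $z_j$, we get $|Q_{j+1}-Q_j|\le6\delta_jQ_j$. So $Q_j$ converges to a unimodular form $Q$, and
\[ |Q_j-Q|\le C\rho_j^{-3/2}Q,\qquad Q/2\le Q_j\le2Q. \]
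By \eqref{e:flatcons}, $Q_j(z_j)\le\delta_j\rho_j^2$, and therefore $E_j\supset E_Q(0,\rho_j/2)$. Writing $P_j(y)=Q_j(y)+p_j\cdot y+Q_j(z_j)$, we obtain
\[ |v(y)-Q(y)-p_j\cdot y|\le C\rho_j^{1/2}\qquad\text{in } E_Q(0,\rho_j/2). \]
Comparing two consecutive values of $j$ gives $|(p_{j+1}-p_j)\cdot y|\le C\rho_j^{-1/2}Q(y)^{1/2}$. Thus $p_j$ converges to some $p$, and the previous estimate holds with $p$ in place of $p_j$. In other words,
\[ |u(x+y)-u(x)-Q(y)-(b+p)\cdot y|\le C(1+Q(y))^{1/4}\qquad\text{for all } y, \]
with $C$ independent of $(x,b)$.

For each $x$, this gives a quadratic polynomial $\Pi_x$ with $\Pi_x(x)=u(x)$ and $|u-\Pi_x|(x+y)\le C(1+Q(y))^{1/4}$. The polynomial $\Pi_x-\Pi_0$ has sublinear growth, so it is constant. Hence $Q$ does not depend on $x$, and $w=u-\Pi_0$ has the required property.
\end{proof}

\section{The Liouville theorem}
\label{s:liouville}

After a linear change of variables of determinant one and the subtraction of an affine function, Lemma \ref{l:asymptotic} says that $u(x)=|x|^2+w(x)$, where
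\begin{equation} \label{e:sqrt}
w(0)=0,\qquad|w(y)-w(x)|\le C_1(1+|y-x|)^{1/2}\quad\text{for all } x,y.
\end{equation}
With $C_1$ fixed, let $\WW$ be the set of all functions $w$ which satisfy \eqref{e:sqrt} and for which $|x|^2+w$ is a solution. If $w\in\WW$, then $w(x_0+\cdot)-w(x_0)\in\WW$ for every $x_0$.

\begin{lemma}[Compactness of $\WW$] \label{l:closed}
The set $\WW$ is compact under locally uniform convergence.
\end{lemma}

\begin{proof}
Let $w_k\in\WW$. The convex functions $u_k=|x|^2+w_k$ are locally uniformly bounded. So a subsequence converges to a convex function $u=|x|^2+w$, where $w$ satisfies \eqref{e:sqrt}. All these functions grow quadratically, so all their sections are bounded. We must check that $u$ is a solution. Fix $x$ and $b\in\partial u(x)$.

Let $x_k$ minimize $u_k(y)-b\cdot y+|y-x|^2$. Then $x_k\to x$, and $b_k=b-2(x_k-x)\in\partial u_k(x_k)$. The functions $(u_k)_{x_k,b_k}$ converge locally uniformly to $u_{x,b}$. The first part of (C) gives $F(u_{x,b})\le0$.

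Now assume that $u_{x,b}\le L|y|^2$ in $\overline{B_{2\eta}}$ for some $L,\eta>0$. This time, let $x_k$ maximize $u_k(y)-b\cdot y-(L+1)|y-x|^2$ over $\overline{B_{2\eta}(x)}$. Then $x_k\to x$ and $b_k=\nabla u_k(x_k)\to b$. For large $k$, the function $v_k=(u_k)_{x_k,b_k}$ satisfies $v_k\le(L+1)|y|^2$ in $B_\eta$. Hence $F(v_k)\ge0$. By \eqref{e:sqrt}, $v_k\le C|y|^2$ in all of $\R^d$, with $C$ independent of $k$. The second part of (C) gives $F(u_{x,b})\ge0$.
\end{proof}

In the next proof, a quadratic penalization produces a contact point between two translates of a solution at which the lower one is touched from above by a paraboloid. Both conditions of Definition \ref{d:solution} can then be used at that point.

\begin{lemma}[There is no remainder] \label{l:zero}
Every $w\in\WW$ is identically zero.
\end{lemma}

\begin{proof}
By \eqref{e:sqrt} and Lemma \ref{l:closed}, the maximum
\[ M=\max\{w(z)-|z|^2: w\in\WW,\ z\in\R^d\}\ge0 \]
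is attained. Since $\WW$ is invariant under translations, every $w\in\WW$ satisfies
\begin{equation} \label{e:M}
w(y)-w(x)\le M+|y-x|^2\qquad\text{for all } x,y.
\end{equation}
If $M=0$, this forces $\nabla w\equiv0$ and we are done.

Assume that $M>0$. Let $(w,z)$ attain the maximum, and let $u=|x|^2+w$. The set
\[ Z=\{x: w(x+z)-w(x)=M+|z|^2\} \]
is closed and contains the origin. We show that it is open.

Let $x\in Z$. As a function of $y$, the inequality \eqref{e:M} is an equality at $y=x+z$. So $u$ is touched from above by a paraboloid at $x+z$. With $b=\nabla u(x+z)$ and $v_1=u_{x+z,b}$, condition (ii) gives $F(v_1)\ge0$. Let
\[ v_2(y)=u(x+y)-u(x)-(b-2z)\cdot y. \]
Expanding the squares and using \eqref{e:M},
\begin{equation} \label{e:diff}
v_2(y)-v_1(y)=M+|z|^2-\big(w(x+y+z)-w(x+y)\big)\ge0.
\end{equation}
In particular $v_2\ge0$. This means that $b-2z\in\partial u(x)$, so (i) gives $F(v_2)\le0$. By (B), $v_1=v_2$ near the origin. By \eqref{e:diff}, $Z$ contains a neighborhood of $x$.

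Therefore $Z=\R^d$, and $w(nz)=n(M+|z|^2)$ for every positive integer $n$. This contradicts \eqref{e:sqrt}.
\end{proof}

Lemmas \ref{l:asymptotic} and \ref{l:zero} together prove our general result.

\begin{thm} \label{t:general}
Let $F$ be admissible. Every solution $u:\R^d\to\R$, in the sense of Definition \ref{d:solution}, is a quadratic polynomial with $\det D^2u=2^d$.
\end{thm}

\section{Some concrete equations}
\label{s:concrete}

\subsection{The conjecture of Caffarelli and Silvestre}

We let $\sigma(r)=\int_{B_r}|y|^2K_0(y)\dd y$, so that $\sigma=\sigma(\infty)$. There are two cases.

\begin{lemma}[Finite second moment] \label{l:finite}
If $\sigma<\infty$, then
\[ F(v)=\frac1\sigma\int v^\sharp(|y|)K_0(y)\dd y-1 \]
is admissible.
\end{lemma}

\begin{proof}
We may assume that $\sigma=1$. Property (A) is clear. Property (C) follows from the pointwise convergence of the rearrangements, by Fatou's lemma and dominated convergence.

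For (B), monotonicity gives $F(v_1)=F(v_2)=0$. Let $K$ be the optimal kernel for $v_2$ from Lemma \ref{l:formula}, which is positive near the origin. Then $\int v_2K=1\le\int v_1K$. So $v_1=v_2$ almost everywhere in $\{K>0\}$, and by continuity they agree near the origin.

For (D), write $F(v)=\int(v^\sharp(|y|)-|y|^2)K_0(y)\dd y$, and let $\tau=1-\sigma(R)$. Under the assumptions of (D$+$),
\[ F(v)\ge\eps(1-\tau)-N\eps\tau. \]
Under those of (D$-$), the same lower bound holds for $-F(v)$. It is positive as soon as $R$ is so large that $(N+1)\tau<1$.
\end{proof}

\begin{lemma}[Infinite second moment] \label{l:infinite}
If $\sigma=\infty$, there is no solution for $F(v)=\int v^\sharp K_0-1$.
\end{lemma}

\begin{proof}
Suppose that $u$ is a solution. By Lemma \ref{l:slide} b), there is $v=u_{x,b}$ to which (ii) applies. Then $\int v^\sharp K_0=1$, so $v$ is coercive. By Lemma \ref{l:slide} a), some $u_{x',b'}$ has rearrangement at least $cr^2$ for small $r$. Applying (i) to it, we see that $\sigma(r)<\infty$ for every finite $r$.

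Let $r$ be large, so that $t=v^\sharp(r)>0$. Apply \eqref{e:john} to $S=\{v<t\}$, and let $y_0$, $b'$ and $v'$ be as in Lemma \ref{l:slide} b). We estimate $v'$ in the whole space. Given $y$, let $\lambda=\max(1,v(y_0+y)/t)$. By convexity $y_0+y\in\lambda\overline S$. The set $\overline S$ contains $0$ and $y_0$, and has diameter at most $2d\rho$ in the norm $Q^{1/2}$. So $Q(y)^{1/2}\le4d\rho\lambda$, and
\[ |(b'-b)\cdot y|\le\frac{8t}{\rho^2}\,Q(y_0-z)^{1/2}Q(y)^{1/2}\le16\,d\,t\lambda. \]
Hence $v'(y)\le17d\max(t,v(y_0+y))$, and so $(v')^\sharp\le17d\max(t,v^\sharp)$. We also know that $(v')^\sharp(r')\le4t(r'/\rho)^2$ for $r'\le\rho/2$. Together these give
\[ (v')^\sharp(r')\le Ct(r'/r)^2\ \text{ for } r'\le r,\qquad(v')^\sharp(r')\le17d\,v^\sharp(r')\ \text{ for } r'\ge r, \]
where $C$ depends only on $d$. By (ii),
\[ 1\le\int(v')^\sharp K_0\dd y\le C\,\frac{v^\sharp(r)}{r^2}\,\sigma(r)+17d\int_{|y|>r}v^\sharp K_0\dd y. \]
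The last term tends to zero as $r\to\infty$. Thus $v^\sharp(r)\ge cr^2/\sigma(r)$ for all $r$ larger than some $r_1$. But then
\[ 1=\int v^\sharp K_0\dd y\ge c\int_{r_1}^\infty\frac{\sigma'(r)}{\sigma(r)}\dd r=\infty. \qedhere \]
\end{proof}

We can now classify the solutions of \eqref{e:main}.

\begin{thm} \label{t:main}
Let $d\ge1$, let $K_0$ be any kernel, and let $\sigma=\int|y|^2K_0(y)\dd y\in(0,\infty]$. A convex function $u:\R^d\to\R$ satisfies $\MA u=1$ in $\R^d$ if and only if $\sigma<\infty$ and $u$ is a quadratic polynomial with $\det D^2u=(2/\sigma)^d$.

In particular, for $K_0=|y|^{-d-s}\chi_{B_1}$ with $0<s<2$, every convex solution is a quadratic polynomial.
\end{thm}

\begin{proof}
Let $u$ be a solution. By Lemma \ref{l:infinite}, $\sigma<\infty$. Then $\sigma u$ is a solution for the admissible operator of Lemma \ref{l:finite}, and Theorem \ref{t:general} applies. Conversely, if $u=Q/\sigma+\text{affine}$, then $u_{x,b}^\sharp(r)=r^2/\sigma$, and $\MA u=1$ by Lemma \ref{l:formula}.
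\end{proof}

\subsection{The operator of Caffarelli and Charro}

In \cite{CC} the infimum is taken only over linear changes of variables. With a truncated kernel, the conclusion is the same.

\begin{thm} \label{t:CC}
Let $K_0$ be a kernel with compact support and $\sigma<\infty$. If $u:\R^d\to\R$ is convex and
\[ \inf_{\det A=1}\ \frac12\int\big(u(x+Ay)+u(x-Ay)-2u(x)\big)K_0(y)\dd y=1\qquad\text{for all } x\in\R^d, \]
then $u$ is a quadratic polynomial.
\end{thm}

\begin{proof}
Since $K_0$ is even, $\sigma u$ is a solution for
\[ F(v)=\frac1\sigma\inf_{\det A=1}\int v(Ay)K_0(y)\dd y-1. \]
We check that $F$ is admissible. Property (A) is clear. This operator is at least as large as the one in Lemma \ref{l:finite}, which gives (D$+$). To get (D$-$), take $A=I$ and $R$ larger than the radius of the support of $K_0$.

Let $v_k\to v$ as in (C). Then $v_k\ge c|y|-C$ for large $k$. Since $K_0$ is bounded below near the origin,
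\[ \int v_k(Ay)K_0(y)\dd y\ge c'\|A\|-C'. \]
So, along any subsequence on which $F(v_k)$ is bounded, almost optimal matrices are bounded. Fatou's lemma then gives $F(v)\le\liminf F(v_k)$. With $v_k=v$, it also shows that the infimum is attained. If $v_k\le C|y|^2$, dominated convergence for each fixed $A$ gives $\limsup F(v_k)\le F(v)$. This proves (C).

For (B), take an optimal matrix $A$ for $v_2$. Then $\int(v_2-v_1)(Ay)K_0(y)\dd y\le0$, so $v_1=v_2$ near the origin.
\end{proof}

\subsection{Caps of constant volume}

The next family of equations is not concave in general.

\begin{thm} \label{t:Phi}
Let $\Phi:[0,\infty)\to[0,\infty)$ be continuous, nonincreasing, and strictly decreasing near zero, with $\Phi(t)\le Ce^{-t}$. Let $0<m<\infty$ and let $u:\R^d\to\R$ be convex. Assume that
\[ \int_{\R^d}\Phi(u_{x,b}(y))\dd y\ge m\qquad\text{for all } x \text{ and } b\in\partial u(x), \]
with equality at the points where $u$ is differentiable. Then $u$ is a quadratic polynomial.
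\end{thm}

\begin{proof}
Replacing $u(x)$ by $u(\lambda x)$, we may assume that $m=\int\Phi(|y|^2)\dd y$. Then $u$ is a solution for $F(v)=m-\int\Phi(v)\dd y$.

Property (A) is clear. In (B) we get $\Phi(v_1)\equiv\Phi(v_2)$, and hence $v_1=v_2$ near the origin. Property (C) follows by dominated convergence, since $v_k\ge c|y|-C$ for large $k$.

In (D$+$) we have $v\ge(1+R^{-2})|y|^2$ in $B_R$. By convexity, $v\ge R|y|$ outside $B_R$. So, for large $R$,
\[ \int\Phi(v)\dd y\le(1+R^{-2})^{-d/2}m+C\int_{|y|>R}e^{-R|y|}\dd y<m. \]
In (D$-$) we have $v\le(1-R^{-2})|y|^2$ in $B_R$. So, for large $R$,
\[ \int\Phi(v)\dd y\ge(1-R^{-2})^{-d/2}m-C\int_{|y|>R}e^{-|y|^2/2}\dd y>m. \]
Thus $F$ is admissible, and Theorem \ref{t:general} applies.
\end{proof}

For $\Phi(t)=e^{-t}$, the integral equals $e^{-u^*(b)}\int e^{b\cdot y-u(y)}\dd y$, where $u^*$ is the Legendre transform of $u$. So a finite convex function whose logarithmic Laplace transform equals $u^*$ plus a constant is quadratic.

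For $\Phi(t)=(h-t)^+$, the integral is the volume of the cap cut from the epigraph of $u$ by a supporting plane raised by $h$. Following \cite{LSW}, the \emph{floating function} $u^{[m]}$ is the supremum of the affine functions $\ell$ with $\int(\ell-u)^+\dd y\le m$.

\begin{cor} \label{c:arch}
Let $u:\R^d\to\R$ be convex, and let $h,m\in(0,\infty)$. Each of the following conditions implies that $u$ is a quadratic polynomial.
\begin{itemize}
\item[a)] Every supporting plane of $u+h$ cuts a cap of volume $m$ from the epigraph of $u$.
\item[b)] $u^{[m]}=u+h$.
\end{itemize}
\end{cor}

\begin{proof}
Part a) is a case of Theorem \ref{t:Phi}. Assume b), and let $\ell$ be a supporting plane of $u+h$ at $x$. If $\int(\ell-u)^+<m$, the same inequality holds for $\ell+\eps$ with $\eps>0$ small. This would give $u^{[m]}(x)>u(x)+h$. So $\int(\ell-u)^+\ge m$.

Suppose now that $u$ is differentiable at $x$. Take affine functions $\ell_k\le u+h$ with $\int(\ell_k-u)^+\le m$ and $\ell_k(x)\to u(x)+h$. Their slopes are bounded, and every limit of the $\ell_k$ supports $u+h$ at $x$. Hence $\ell_k\to\ell$, and Fatou's lemma gives $\int(\ell-u)^+\le m$. Theorem \ref{t:Phi} applies again.
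\end{proof}

\section{Some remarks and open questions}
\label{s:remarks}

\subsection{Viscosity solutions}

For the kernel $K_0=|y|^{-d-s}\chi_{B_1}$ of the conjecture, Theorem \ref{t:main} also holds for convex viscosity solutions as defined in \cite[Section 6.3]{CS}. It is enough to check Definition \ref{d:solution}. Let $v=u_{x,b}$.

Testing with the supporting plane in $B_\rho(x)$ gives $\int(v^\sharp-\sup_{B_\rho}v)^+K_0\le1$. Letting $\rho\to0$, we get (i).

If $v\le C|y|^2$ near the origin, we test with this paraboloid in $B_\rho(x)$. This gives $\int(v+C\psi_\rho)^\sharp K_0\ge1$, where $\psi_\rho$ is the convex function equal to $|y|^2$ in $B_\rho$ and to $2\rho|y|-\rho^2$ outside. As $\rho\to0$, these rearrangements decrease to $v^\sharp$, and they are bounded by $C'r^2$ for $r\le1$. Dominated convergence gives (ii).

\subsection{The role of the strong comparison principle}

Condition (B) cannot be dropped from Theorem \ref{t:general}. In dimension one, $F(v)=v(1)+v(-1)-2$ satisfies (A), (C) and (D), but the convex function $x^2+\frac1{100}\cos(2\pi x)$ is a solution. Condition (B) is used only in Lemma \ref{l:zero}, so the conclusion of Lemma \ref{l:asymptotic} holds without it.

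A natural equation which we do not cover prescribes the measure of the sections at one height.

\medskip\noindent\textbf{Question.} Let $d\ge2$, and assume that $|\{u_{x,b}<1\}|$ is a finite constant independent of $(x,b)$. Is $u$ a quadratic polynomial?

\subsection{Periodic right hand sides}

Caffarelli and Li \cite{CL2} proved that a convex solution of $\det D^2u=f$ in $\R^d$, with $f$ smooth, positive and periodic, is a quadratic polynomial plus a periodic function. In the nonlocal case there is no reason for the equation seen at large scales to be the classical one, so Lemma \ref{l:blowdown} would need a substitute.

\medskip\noindent\textbf{Question.} Does the same conclusion hold for $\MA u=f$?

\end{document}
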